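\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Lone}{\mathrm{L}^1}
\newcommand{\ul}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bfseries Dilations and generators of nonlinear semigroups\\ on Banach spaces and $\Lone$-spaces}
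\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a strongly continuous semigroup of order preserving nonlinear isometries of $\Lone(0,1)$ which is not generated by any accretive operator. So the Crandall--Liggett generation theorem has no converse on general Banach spaces, which answers a question going back to 1971. We also prove that the converse does hold for semigroups defined on $\ell^1$. Consequently, a separable $\Lone$-space satisfies the nonlinear Hille--Yosida theorem if and only if it is purely atomic. The result on $\ell^1$ comes from an ultraproduct of discrete generators, whose continuous part dilates any semigroup of nonlinear contractions on a closed convex set to a semigroup having a generator.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics subject classification:} Primary 47H20, 47H06; Secondary 46B08, 47A20, 60G55.\\
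\emph{Key words and phrases:} nonlinear semigroups, accretive operators, dilations, ultraproducts.}}

\section{Introduction}

The passage from a semigroup of operators to its generator, and back, lies at the root of the theory of evolution equations. For linear contractions, the Hille--Yosida theorem shows that both directions are always possible. A classical result of Crandall and Liggett \cite{CL1} says that one of the two directions survives without linearity, on any real Banach space $X$. Recall that an operator $A\subset X\times X$ is \emph{accretive} if
$$
\norm{y-y'}\leq\norm{y-y'+\lambda(v-v')},\qquad (y,v),(y',v')\in A,\ \lambda>0.
$$
Suppose in addition that
\begin{equation}\label{range}
\overline{\Dom A}\subset\Ran(\Id+\lambda A)\quad\text{for all small }\lambda>0.
\end{equation}
Their theorem states that the limits
\begin{equation}\label{expo}
S_t(x)=\lim_{m\to\infty}\Big(\Id+\frac tm A\Big)^{-m}(x),\qquad x\in\overline{\Dom A},\ t\geq0,
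\end{equation}
exist and define a contraction semigroup on $\overline{\Dom A}$, in the following sense.

\begin{defi}\label{def-gen}
Let $C$ be a closed subset of $X$. A contraction semigroup on $C$ is a family $(S_t)_{t\geq0}$ of $1$-Lipschitz maps $S_t\colon C\to C$ such that $S_0=\Id$, $S_sS_t=S_{s+t}$ and $t\mapsto S_t(x)$ is continuous for any $x\in C$. A generator of this semigroup is an accretive operator $A$ with $\overline{\Dom A}=C$ which satisfies \eqref{range} and \eqref{expo}.
\end{defi}

The other direction is the \emph{nonlinear Hille--Yosida problem}: does every contraction semigroup on a closed convex subset of a Banach space have a generator? We refer to \cite{Cra} for a survey of the theory.

On Hilbert spaces the answer is positive, by the work of K\=omura \cite{Kom} and of Crandall and Pazy \cite{CP}. For other spaces the problem was taken up by Crandall and Liggett in \cite{CL2}. They showed that the natural approximate resolvents converge in dimension two and can diverge in dimension three. This does not prevent the existence of a generator, since in finite dimension one can pass to a subsequence. Later, Baillon \cite{Bai} gave a positive answer for uniformly smooth spaces, and Reich \cite{Re1,Re2} for reflexive spaces with a uniformly G\^ateaux differentiable norm. In the negative direction, it is known from \cite{CL1} that the orbits may be nowhere differentiable, but that example does have a generator. To our knowledge, the general problem has remained open. This includes the case of $\Lone$, the space used for conservation laws and porous medium equations.

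Our main result solves the problem in the negative.

\begin{thm}\label{thm-main}
There exists a contraction semigroup $(S_t)_{t\geq0}$ on the whole space $\Lone(0,1)$, consisting of order preserving isometries, which has no generator. Moreover, there is no accretive operator $A$, with or without the condition \eqref{range}, such that all its orbits are mild solutions of $u'+Au\ni0$.
\end{thm}

The failure persists on a weakly compact convex set, see Corollary \ref{cor-compact}. In the opposite direction, we obtain a positive answer on $\ell^1$, which is neither reflexive nor smooth. This leads to the following classification.

\begin{thm}\label{thm-class}
Let $X$ be a separable $\Lone$-space. Every contraction semigroup on $X$ has a generator if and only if $X$ is isometric to $\ell^1(I)$ for some set $I$.
\end{thm}

Our method in Sections \ref{sec-dilation} and \ref{sec-l1} is taken from dilation theory. To dilate a continuous semigroup of Markov maps on a von Neumann algebra, Arhancet \cite{Arh}, building on Fendler \cite{Fen}, proceeds in three steps. He solves the problem for each single map $T_{1/n}$. He then forms an ultraproduct of the solutions, on which continuity is lost. Finally, he separates the continuous part from the rest, in the manner of de Leeuw and Glicksberg \cite{DLG}.

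In our problem the discrete step is easy, since $n(\Id-S_{1/n})$ always has a resolvent. The ultraproduct $\cA$ of these operators generates a dilation of the given semigroup on its continuous part (Theorem \ref{thm-dilation}). It remains to decide whether $\cA$ can be brought back to $X$. On $\ell^1$ the weak* limit does this. For Theorem \ref{thm-main}, we let a sequence of measure preserving symmetries act on an ultrapower. If a generator existed, it would produce values of $\cA$ which are both continuous and totally discontinuous for these symmetries, hence zero.

Two further ideas come from elsewhere. The semigroup of Theorem \ref{thm-main} applies monotone and mean preserving random maps to the values of a function. This is the mechanism of Alspach's fixed point free isometry \cite{Als}, used here in continuous time and at infinitely many scales; see also \cite{CT}. The comparison of two slightly different copies of a noise is modeled on the work of Tsirelson \cite{Tsi} and on Warren's study of sticky Brownian motion \cite{War}. No result from these four papers is needed.

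Section \ref{sec-prelim} collects the classical facts that we use. The dilation is built in Section \ref{sec-dilation} and applied to $\ell^1$ in Section \ref{sec-l1}. We define the semigroup on $\Lone$ in Section \ref{sec-concrete} and prove Theorem \ref{thm-main} in Section \ref{sec-nogen}. Section \ref{sec-appl} contains the proof of Theorem \ref{thm-class} and the weakly compact example.

\section{Preliminaries}\label{sec-prelim}

\paragraph{Accretive operators}
All Banach spaces are real. For $x,w\in X$ we set
$$
[x,w]=\inf_{\lambda>0}\frac{\norm{x+\lambda w}-\norm{x}}{\lambda}
=\lim_{\lambda\downarrow0}\frac{\norm{x+\lambda w}-\norm{x}}{\lambda}.
$$
We have $|[x,w]|\leq\norm{w}$, $[-x,-w]=[x,w]$ and $[x,-x]=-\norm{x}$. On an $\ell^1$-sum of two spaces, the bracket is the sum of the brackets of the components. On an $\Lone$-space,
\begin{equation}\label{bracket}
[x,w]=\int_{\{x\neq0\}}\sgn(x)w+\int_{\{x=0\}}|w|.
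\end{equation}
An operator $A$ is accretive if and only if $[y-y',v-v']\geq0$ for all $(y,v),(y',v')\in A$. It is \emph{$m$-accretive} if moreover $\Ran(\Id+\lambda A)=X$ for one, or equivalently for all, $\lambda>0$.

\paragraph{Mild and integral solutions}
A \emph{mild solution} of $u'+Au\ni0$ is a continuous function which is, on each bounded interval, a uniform limit of solutions of implicit Euler schemes whose mesh and total error tend to $0$. It takes its values in $\overline{\Dom A}$. The orbits \eqref{expo} are mild solutions. An \emph{integral solution} is a continuous function $u\colon\R^+\to X$ such that
$$
\norm{y-u(t)}\leq\norm{y-u(s)}+\int_s^t[y-u(\tau),v]\dd\tau,\qquad (y,v)\in A,\ 0\leq s\leq t.
$$
The following result is due to B\'enilan \cite{Ben}, see also \cite{Cra} and \cite[Section 4.1]{Bar}.

\begin{thm}\label{thm-Benilan}
Let $A$ be an accretive operator.
\begin{enumerate}
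\item Any mild solution is an integral solution.
\item If $A$ is $m$-accretive and $\Dom A$ is dense, then any integral solution $u$ is the orbit \eqref{expo} of $u(0)$.
\end{enumerate}
\end{thm}

\paragraph{Admissible pairs}
Let $(S_t)_{t\geq0}$ be a contraction semigroup on $C$. We say that a pair $(y,v)\in X\times X$ is \emph{admissible} if
\begin{equation}\label{adm}
\norm{y-S_tz}\leq\norm{y-z}+\int_0^t[y-S_\tau z,v]\dd\tau,\qquad z\in C,\ t\geq0.
\end{equation}
By Theorem \ref{thm-Benilan}, any element of a generator is admissible. There is a partial converse.

\begin{lemma}\label{lem-converse}
Suppose that $C=X$ and that $A$ is an $m$-accretive operator consisting of admissible pairs. Then $A$ is a generator of $(S_t)_{t\geq0}$.
\end{lemma}

\begin{proof}
Let $x\in X$ and $\lambda>0$. Write $x=y+\lambda v$ with $(y,v)\in A$ and put $\delta=\sup_{\tau\leq\lambda}\norm{S_\tau x-x}$. For $\tau\leq\lambda$ we have
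$$
\lambda[y-S_\tau x,v]\leq\norm{x-S_\tau x}-\norm{y-S_\tau x}\leq2\delta-\norm{y-x}.
$$
So \eqref{adm} with $z=x$ and $t=\lambda$ gives $\norm{y-x}-\delta\leq2\delta$. Letting $\lambda\to0$, we see that $\Dom A$ is dense. By \eqref{adm} and the semigroup law, the orbits are integral solutions, and Theorem \ref{thm-Benilan} applies.
\end{proof}

\paragraph{Ultrapowers}
We fix a free ultrafilter $\ul$ on the positive integers. The ultrapower $X^\ul$ consists of the classes $(x_n)^\ul$ of bounded sequences of $X$, with the norm $\lim_\ul\norm{x_n}$. We identify $X$ with the subspace of constant sequences. If $C\subset X$ is closed and convex, so is the set $C^\ul$ of classes of bounded sequences of $C$.

\section{Dilations of nonlinear semigroups on Banach spaces}\label{sec-dilation}

In this section, $(S_t)_{t\geq0}$ is a contraction semigroup on a nonempty closed convex subset $C$ of $X$. For $n\geq1$ we put
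$$
T_n=S_{1/n},\qquad A_n=n(\Id-T_n).
$$
By the triangle inequality, $A_n$ is accretive. Given $x\in C$ and $\lambda>0$, Banach's fixed point theorem provides a unique $y\in C$ with $(1+n\lambda)y=x+n\lambda T_ny$, that is, $y+\lambda A_ny=x$. We write $y=R_{n,\lambda}x$. The map $R_{n,\lambda}$ is $1$-Lipschitz and satisfies
\begin{equation}\label{basic}
(1+n\lambda)\norm{R_{n,\lambda}x-T_nz}\leq\norm{x-T_nz}+n\lambda\norm{R_{n,\lambda}x-z},\qquad x,z\in C.
\end{equation}
Estimates of the following type are classical, see \cite{CL1,CL2,Kob}.

\begin{lemma}\label{lem-est}
Let $x\in C$ and $\lambda>0$.
\begin{enumerate}
\item For $m\geq1$, we have $\norm{R_{n,\lambda}x-x}\leq\big(2+\frac{n\lambda}{m}\big)\max_{j\leq m}\norm{T_n^jx-x}$.
\item For $m,j\geq0$, we have $\norm{R_{n,\lambda}^mx-T_n^jx}\leq\big((m\lambda-\frac jn)^2+m\lambda^2+\frac{j}{n^2}\big)^{1/2}\norm{A_nx}$.
\end{enumerate}
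\end{lemma}

\begin{proof}
1. Denote the maximum by $\delta$ and let $d_j=\norm{R_{n,\lambda}x-T_n^jx}$. For $1\leq j\leq m$ we have $|d_j-d_0|\leq\delta$, and \eqref{basic} gives $d_j\leq\delta+n\lambda(d_{j-1}-d_j)$. Summing over $j$, we get $m(d_0-\delta)\leq m\delta+n\lambda\delta$.

2. Denote the left-hand side by $d_{m,j}$ and the expression under the square root by $q_{m,j}$. The estimate holds if $m=0$ or $j=0$, because $\norm{T_nx-x}=\frac1n\norm{A_nx}$ and $\norm{R_{n,\lambda}x-x}\leq\lambda\norm{A_nx}$. For $m,j\geq1$, the inequality \eqref{basic} and a direct computation give
$$
d_{m,j}\leq\frac{d_{m-1,j}+n\lambda d_{m,j-1}}{1+n\lambda},\qquad
q_{m,j}=\frac{q_{m-1,j}+n\lambda q_{m,j-1}}{1+n\lambda}.
$$
We conclude by induction on $m+j$, using the concavity of the square root.
\end{proof}

Now we define an operator in $X^\ul$ by
$$
\cA=\big\{\big((x_n)^\ul,(A_nx_n)^\ul\big) : x_n\in C,\ (x_n)\text{ and }(A_nx_n)\text{ are bounded}\big\}.
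$$
For $x=(x_n)^\ul\in C^\ul$ and $\delta>0$, let $\gamma_x(\delta)=\lim_\ul\max_{j\leq\delta n}\norm{T_n^jx_n-x_n}$. The \emph{continuous part} of $C^\ul$ is the set
$$
C_c=\big\{x\in C^\ul : \gamma_x(\delta)\to0\text{ as }\delta\to0\big\}.
$$
It contains $C$. It is closed, since $|\gamma_x(\delta)-\gamma_{x'}(\delta)|\leq2\norm{x-x'}$.

\begin{thm}\label{thm-dilation}
The operator $\cA$ is a generator of a contraction semigroup $(U_t)_{t\geq0}$ on $C_c$, and
$$
U_tx=S_tx,\qquad x\in C,\ t\geq0.
$$
Moreover, $C^\ul\subset\Ran(\Id+\lambda\cA)$ for any $\lambda>0$. In particular, $\cA$ is $m$-accretive if $C=X$.
\end{thm}

\begin{proof}
Accretivity passes to the limit along $\ul$. Take $m=\lceil n\lambda\rceil$ in the first part of Lemma \ref{lem-est}. For fixed $x\in C$, it shows that the sequence $(R_{n,\lambda}x)_n$ is bounded. Hence $R_\lambda\big((x_n)^\ul\big)=(R_{n,\lambda}x_n)^\ul$ defines a map on $C^\ul$. For $x\in C^\ul$, we have $(R_\lambda x,\lambda^{-1}(x-R_\lambda x))\in\cA$, which proves the assertion about the range.

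The same estimate gives $\norm{R_\lambda x-x}\leq3\gamma_x(2\lambda)$, so that $C_c\subset\overline{\Dom\cA}$. Conversely, if $(x,w)\in\cA$ then $\gamma_x(\delta)\leq\delta\norm{w}$. Thus $\overline{\Dom\cA}=C_c$, and the Crandall--Liggett theorem provides the semigroup $(U_t)_{t\geq0}$.

Finally, let $(x,w)\in\cA$ with $x=(x_n)^\ul$, and let $t>0$. By the second part of Lemma \ref{lem-est},
$$
\big\|R_{t/m}^mx-\big(T_n^{\lfloor nt\rfloor}x_n\big)^\ul\big\|\leq\frac{t}{\sqrt m}\norm{w}.
$$
So $U_tx=(T_n^{\lfloor nt\rfloor}x_n)^\ul$ on $\Dom\cA$, hence on $C_c$ by density. For $x\in C$, the right-hand side equals $S_tx$.
\end{proof}

\section{Generators of semigroups on $\ell^1$-spaces}\label{sec-l1}

On $\ell^1$, the role of the conditional expectation onto the original algebra in \cite{Arh} is played by the coordinatewise limit.

\begin{thm}\label{thm-l1}
Let $X$ be an $\ell^1$-sum of finite-dimensional Banach spaces. Any contraction semigroup on $X$ has an $m$-accretive generator.
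\end{thm}

\begin{proof}
Let $\E\colon X^\ul\to X$ be the coordinatewise limit along $\ul$. This is a contractive linear projection. For $z\in X$ and $s\in\ker\E$ we have $\norm{z+s}=\norm{z}+\norm{s}$: this is clear when $z$ has finite support, and follows in general by density. Thus $X^\ul=X\oplus_1\ker\E$.

For $x\in X$, write $(\Id+\cA)^{-1}x=y_x+s_x$ with $y_x\in X$ and $s_x\in\ker\E$. Put $v_x=x-y_x$, so that $(y_x+s_x,v_x-s_x)\in\cA$. Consider the operator
$$
A=\{(y_x,v_x) : x\in X\}.
$$
Clearly $\Ran(\Id+A)=X$. The accretivity of $\cA$ gives
$$
0\leq[y_x-y_{x'},v_x-v_{x'}]-\norm{s_x-s_{x'}}.
$$
So $A$ is $m$-accretive. Moreover, the pair $(y_x+s_x,v_x-s_x)$ is admissible for $(U_t)_{t\geq0}$. For $z\in X$, Theorem \ref{thm-dilation} therefore yields
$$
\norm{y_x-S_tz}+\norm{s_x}\leq\norm{y_x-z}+\norm{s_x}+\int_0^t\big([y_x-S_\tau z,v_x]-\norm{s_x}\big)\dd\tau.
$$
Hence $(y_x,v_x)$ is admissible for $(S_t)_{t\geq0}$. We conclude with Lemma \ref{lem-converse}.
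\end{proof}

\section{A concrete semigroup on $\Lone$}\label{sec-concrete}

\paragraph{The noise}
For any integer $k\geq0$, let $\omega_k$ be a Poisson point process on $(0,\infty)\times[0,1)$ with intensity $8^k\dd a\dd u$. We take these processes independent and denote by $(\Omega,\Prob)$ the canonical space of $\omega=(\omega_k)_{k\geq0}$. A point $(a,u)\in\omega_k$ is said to have \emph{level} $k$, \emph{age} $a$ and \emph{mark} $u$. Almost surely, all ages are distinct. The space $(\Omega,\Prob)$ is standard and has no atom, so we may identify $\Lone(\Omega)$ with $\Lone(0,1)$. Integrals without a specified measure are taken with respect to $\Prob$.

Let $\theta_t\colon\Omega\to\Omega$ be the map which erases the points of age at most $t$ and subtracts $t$ from the other ages. It preserves $\Prob$, and $\theta_s\theta_t=\theta_{s+t}$. The erased points are independent of $\theta_t(\omega)$. For any $f\in\Lone(\Omega)$ we have $f\circ\theta_t\to f$ in norm as $t\to0$. Indeed, this is clear for bounded functions of the numbers of points in finitely many bounded rectangles, and these functions are dense.

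We define a linear operator $P_t$ on $\Lone(\Omega)$ by integrating out the points of age at most $t$:
$$
(P_tf)\circ\theta_t=\E(f\,|\,\theta_t),\qquad\text{that is,}\qquad\int_\Gamma P_tf=\int_{\theta_t^{-1}\Gamma}f
$$
for any event $\Gamma$. These operators form a semigroup of positive contractions. It is strongly continuous because $P_t(f\circ\theta_t)=f$. By approximation with functions of the points of bounded age, $P_tf\to\int f$ as $t\to\infty$.

Let $\cH_t$ be the $\sigma$-algebra generated by $\theta_t$ and by the levels and ages of all points. Given $\cH_t$, the marks of the points of age at most $t$ are independent and uniform. Let $\Lambda_{k,t}\in\cH_t$ be the event that some point has level at most $k$ and age at most $t$. Note that
\begin{equation}\label{Lambda}
\Prob(\Lambda_{k,t})\leq8^{k+1}t.
\end{equation}

\paragraph{Random roundings}
Let $D_k=2^{-k}\Z$. To a point of level $k$ and mark $u$ we attach the map
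$$
\rho_{k,u}\colon\R\to D_k,\qquad x\mapsto2^{-k}\lfloor2^kx+u\rfloor.
$$
It is nondecreasing, fixes each element of $D_k$, and satisfies
$$
|\rho_{k,u}(x)-x|\leq2^{-k},\qquad\int_0^1\rho_{k,u}(x)\dd u=x.
$$
Observe that each set $D_j$ is invariant under all these maps.

Let $\varphi^n_t(\omega)\colon\R\to\R$ be the composition of the maps attached to the finitely many points of level at most $n$ and age at most $t$, the oldest acting first. We set
$$
(S^n_tf)(\omega)=\varphi_t^n(\omega)\big(f(\theta_t\omega)\big),\qquad f\in\Lone(\Omega).
$$

\begin{prop}\label{prop-S}
The limit $S_tf=\lim_nS^n_tf$ exists in $\Lone(\Omega)$ and defines a contraction semigroup of order preserving isometries on $\Lone(\Omega)$. For $f,g\in\Lone(\Omega)$ and $k\geq0$, the following properties hold almost everywhere.
\begin{enumerate}
\item[(a)] $S_tf\leq S_tg$ on $\theta_t^{-1}\{f\leq g\}$. In particular, $S_tf=S_tg$ on $\theta_t^{-1}\{f=g\}$.
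\item[(b)] $\E(S_tf\,|\,\cH_t)=f\circ\theta_t$ and $|S_tf-f\circ\theta_t|\leq1$. In particular, $P_tS_tf=f$.
\item[(c)] $S_tf=S^k_tf$ on $\theta_t^{-1}\{f\in D_k\}$.
\item[(d)] $S_tf\in D_k$ on the event that some point has level $k$ and age at most $t$.
\end{enumerate}
\end{prop}

\begin{proof}
For $n\geq k$, the four properties hold with $S^n_t$ in place of $S_t$. Indeed, (a) comes from monotonicity, and (c) and (d) from the invariance of $D_k$. For (b), we integrate the marks one at a time and note that each rounding preserves the intervals $[m,m+1]$, $m\in\Z$.

By (a), we have $|S_t^nf-S^n_tg|=(\sgn(f-g)\circ\theta_t)(S^n_tf-S^n_tg)$. So (b) shows that $S^n_t$ is an isometry. The identity $\varphi^n_{s+t}(\omega)=\varphi^n_t(\omega)\circ\varphi^n_s(\theta_t\omega)$ gives the semigroup law. Finally $\norm{S^n_tf-f\circ\theta_t}\leq\Prob(\Lambda_{n,t})$, which gives the strong continuity.

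Next, we compare two consecutive values of $n$. In the composition $\varphi_t^{n+1}$, the value lies in $D_{n+1}$ as soon as one map has acted. From then on, the points of level $n+1$ have no effect. Hence
$$
\varphi^{n+1}_t(x)=\varphi^n_t(x'),
$$
where $x'=\rho_{n+1,u}(x)$ if the first point to act has level $n+1$ and mark $u$, and $x'=x$ otherwise. Take $x=f\circ\theta_t$ and condition on $\cH_t$ and $\omega_{n+1}$. Then $x$ and $x'$ are fixed, while $\varphi^n_t$ is still nondecreasing and mean preserving. So the conditional expectation of $|\varphi^n_t(x')-\varphi^n_t(x)|$ equals $|x'-x|$, and
$$
\norm{S^{n+1}_tf-S^n_tf}\leq2^{-n-1}.
$$
Thus $S^n_tf$ converges, uniformly in $t$ and $f$, and all the stated properties pass to the limit.
\end{proof}

\section{Absence of a generator}\label{sec-nogen}

Throughout this section, $(y,v)$ is an admissible pair for the semigroup of Proposition \ref{prop-S}. For $t>0$ we put
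$$
v_t=\frac{y-S_ty}{t}.
$$
Taking $z=y$ in \eqref{adm}, we see that $\norm{v_t}\leq\norm{v}$. So we can consider the element
$$
w=(v_{1/n})^\ul
$$
of $\Lone(\Omega)^\ul$. It satisfies $(y,w)\in\cA$, where $\cA$ is the generator of the dilation of Section \ref{sec-dilation}. We will prove that $w=0$. The first lemma shows that the functions $v_t$ live on small sets.

\begin{lemma}\label{lem-dyadic}
Almost everywhere, $y$ is a dyadic rational. Moreover, $\Prob(v_t\neq0)\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Take $t=4^{-k}$. By property (d), we have $S_ty\in D_k$ outside an event of probability $\mathrm{e}^{-2^k}$. Hence
$$
\int\dist(2^ky,\Z)\leq2^k\norm{y-S_ty}+\mathrm{e}^{-2^k}\leq2^{-k}\norm{v}+\mathrm{e}^{-2^k}.
$$
The right-hand side is summable, so $\dist(2^ky,\Z)\to0$ almost everywhere. Since $\dist(2x,\Z)=2\dist(x,\Z)$ whenever $\dist(x,\Z)\leq\frac14$, this sequence is eventually zero. This proves the first claim.

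For each dyadic rational $r$, we have $1_{\{y=r\}}\circ\theta_t\to1_{\{y=r\}}$ in norm. There are countably many such $r$, so $\Prob(y\circ\theta_t\neq y)\to0$. By (c), we have $S_ty=y\circ\theta_t$ outside $\Lambda_{k,t}\cup\theta_t^{-1}\{y\notin D_k\}$. Therefore $\limsup_{t\to0}\Prob(v_t\neq0)\leq\Prob(y\notin D_k)$ for any $k$, and the second claim follows.
\end{proof}

Now we turn \eqref{adm} into a pointwise inequality. For real numbers $x$ and $b$, let
$$
\beta(x,b)=b\,1_{\{x>0\}}+b^+1_{\{x=0\}}.
$$
Note that $\beta(x,b)\leq b^+$. In the time integrals below, we use jointly measurable versions of the orbits.

\begin{lemma}\label{lem-local}
For any $g\in\Lone(\Omega)$, any sign $\epsi=\pm1$ and any $t>0$, we have almost everywhere
\begin{equation}\label{local}
P_t\big((\epsi(y-S_tg))^+\big)\leq(\epsi(y-g))^++\int_0^tP_\tau\big(\beta(\epsi(y-S_\tau g),\epsi v)\big)\dd\tau.
\end{equation}
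\end{lemma}

\begin{proof}
For $x\in\Lone(\Omega)$ we have $\norm{x}=2\int(\epsi x)^+-\epsi\int x$. By \eqref{bracket}, we also have $[x,v]=2\int\beta(\epsi x,\epsi v)-\epsi\int v$. Since $S_t$ preserves the integral, \eqref{adm} can be written
$$
\int(\epsi(y-S_tz))^+\leq\int(\epsi(y-z))^++\int_0^t\!\!\int\beta(\epsi(y-S_\tau z),\epsi v)\dd\tau-\frac{\epsi t}{2}\int v.
$$
Let $\Gamma$ be an event and $M>0$. We choose $z=g$ on $\Gamma$ and $z=y+\epsi M$ outside $\Gamma$. On $\theta_\tau^{-1}\Gamma$, we have $S_\tau z=S_\tau g$ by (a). Outside this set, (b) gives
$$
\epsi(y-S_\tau z)\leq\epsi(y-y\circ\theta_\tau)+1-M.
$$
Letting $M\to\infty$, we obtain by dominated convergence
$$
\int_{\theta_t^{-1}\Gamma}(\epsi(y-S_tg))^+\leq\int_\Gamma(\epsi(y-g))^++\int_0^t\!\!\int_{\theta_\tau^{-1}\Gamma}\beta(\epsi(y-S_\tau g),\epsi v)\dd\tau-\frac{\epsi t}{2}\int v.
$$
The choice $\Gamma=\emptyset$, with both signs, shows that $\int v=0$. Since $\Gamma$ is arbitrary, \eqref{local} follows from the definition of $P_t$.
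\end{proof}

Let $m_t=\frac1t\int_0^tP_\tau|v|\dd\tau$. These functions converge to $|v|$ in $\Lone(\Omega)$ as $t\to0$.

\begin{lemma}\label{lem-vt}
The following assertions hold.
\begin{enumerate}
\item For any $t>0$, we have $P_t|v_t|\leq m_t$.
\item We have $P_ty=y+tP_tv_t$, and $P_tv_t\to v$ in $\Lone(\Omega)$ as $t\to0$.
\item For any fixed $k$, we have $\int_{\Lambda_{k,t}}|v_t|\to0$ as $t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Take $g=y$ in \eqref{local}, use $\beta(x,b)\leq b^+$, and add the inequalities for the two signs.

2. The identity follows from $P_tS_ty=y$. Take $g=y-\epsi M$ in \eqref{local}. The left-hand side is at least $\epsi P_t(y-S_tg)=\epsi(P_ty-y)+M$, and the first term on the right equals $M$. By (b), $\epsi(y-S_\tau g)$ tends to $+\infty$ with $M$. We cancel $M$ and pass to the limit to get $\epsi(P_ty-y)\leq\epsi\int_0^tP_\tau v\dd\tau$. As this holds for both signs,
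$$
P_tv_t=\frac1t\int_0^tP_\tau v\dd\tau,
$$
which tends to $v$.

3. Fix $\delta>0$, take $g=y+\epsi\delta$ and integrate \eqref{local} over $\Omega$. We obtain
$$
\int(\epsi(y-S_tg))^+\leq\int_0^t\!\!\int_{\{\epsi(y-S_\tau g)\geq0\}}|v|\dd\tau.
$$
Since $\epsi(y-S_\tau g)\to-\delta$ in norm as $\tau\to0$, the right-hand side is $o(t)$. By (a) and (b), the function $\epsi(S_tg-S_ty)$ is nonnegative, and its conditional expectation given $\cH_t$ equals $\delta$. Now
$$
t(\epsi v_t)^+\leq(\epsi(y-S_tg))^++\epsi(S_tg-S_ty).
$$
We integrate over $\Lambda_{k,t}\in\cH_t$ and use \eqref{Lambda}. This gives $\limsup_{t\to0}\int_{\Lambda_{k,t}}(\epsi v_t)^+\leq8^{k+1}\delta$, and $\delta$ is arbitrary.
\end{proof}

\paragraph{A discontinuous action on the ultrapower}
Let $\widehat\Omega=\Omega\times\Omega$, with the product probability, which we still denote by $\Prob$. We regard functions and events on $\Omega$ as depending on the first coordinate of $(\omega,\omega')\in\widehat\Omega$. The map $\theta_t$ acts on both coordinates. The corresponding operator $P_t$ on $\Lone(\widehat\Omega)$ extends the previous one.

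Let $\sigma_k$ be the measure preserving involution of $\widehat\Omega$ which exchanges $\omega_j$ and $\omega'_j$ for all $j>k$. We write $\sigma_kf=f\circ\sigma_k$. It commutes with $\theta_t$ and with $P_t$. Functions of finitely many levels are dense, so
\begin{equation}\label{cont}
\norm{\sigma_kf-f}\xrightarrow[k\to\infty]{}0,\qquad f\in\Lone(\widehat\Omega).
\end{equation}
The $\sigma_k$ also act by isometries on $\Lone(\widehat\Omega)^\ul$, where \eqref{cont} is no longer true for all elements. The next lemma says that $w$ belongs to the continuous part of this action.

\begin{lemma}\label{lem-continuous}
We have $\norm{\sigma_kw-w}\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Consider the event $\Gamma_k=\{y=\sigma_ky\}\cap\{y\in D_k\}$, which is invariant under $\sigma_k$. By Lemma \ref{lem-dyadic} and by \eqref{cont} applied to the functions $1_{\{y=r\}}$, we have $\Prob(\Gamma_k)\to1$. Fix $k$ and put
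$$
d=y-\sigma_ky,\qquad e_t=v_t-\sigma_kv_t.
$$
The random map $\varphi_t^k$ only involves the levels at most $k$, so it is unchanged by $\sigma_k$. By (c), we deduce that $S_ty=\sigma_k(S_ty)$ on $\theta_t^{-1}\Gamma_k$. Hence $d=te_t$ on this set.

Moreover, $d$ vanishes on $\Gamma_k$, and $P_td=d+tP_te_t$ by Lemma \ref{lem-vt}. Using $P_t|d|\geq|P_td|$, we obtain
$$
\norm{d}=t\int_{\theta_t^{-1}\Gamma_k}|e_t|+\int_{\Gamma_k^c}P_t|d|
\geq t\int_{\theta_t^{-1}\Gamma_k}|e_t|+\norm{d}-t\norm{P_te_t}.
$$
So the integral of $|e_t|$ over $\theta_t^{-1}\Gamma_k$ is at most $\norm{P_te_t}$. Its integral over the complement is at most $2\int_{\Gamma_k^c}P_t|v_t|\leq2\int_{\Gamma_k^c}m_t$.

We add the two bounds, take $t=1/n$ and pass to the limit along $\ul$. By the second part of Lemma \ref{lem-vt},
$$
\norm{w-\sigma_kw}\leq\norm{v-\sigma_kv}+2\int_{\Gamma_k^c}|v|.
$$
Both terms tend to $0$ as $k\to\infty$.
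\end{proof}

On the other hand, each $\sigma_k$ moves $w$ as far as possible.

\begin{lemma}\label{lem-discontinuous}
For any $k\geq0$, we have $\norm{\sigma_kw-w}=2\norm{w}$.
\end{lemma}

\begin{proof}
Let $\chi_t$ be the indicator function of $\{\sigma_kv_t\neq0\}$. Pointwise,
$$
|v_t-\sigma_kv_t|\geq|v_t|+|\sigma_kv_t|-2|v_t|\chi_t.
$$
So it suffices to show that $\int|v_t|\chi_t\to0$ as $t\to0$. Write $\Lambda=\Lambda_{k,t}$. The integral over $\Lambda$ tends to $0$ by the third part of Lemma \ref{lem-vt}.

The event $\Lambda^c$ is independent of $\theta_t$, and its probability $p_t$ tends to $1$. Condition on this event and on $\theta_t(\omega,\omega')$. Then $v_t$ is a function of the points of $\omega$ of level larger than $k$ and age at most $t$, whereas $\chi_t$ is a function of the corresponding points of $\omega'$. So these two random variables are conditionally independent. This means that
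$$
P_t\big(1_{\Lambda^c}|v_t|\chi_t\big)=\frac{1}{p_t}P_t\big(1_{\Lambda^c}|v_t|\big)P_t\big(1_{\Lambda^c}\chi_t\big)\leq\frac{1}{p_t}\,m_t\,P_t\chi_t.
$$
We have $0\leq P_t\chi_t\leq1$, and $\int P_t\chi_t=\Prob(v_t\neq0)\to0$ by Lemma \ref{lem-dyadic}. Since $m_t$ converges in $\Lone$, the integral of the right-hand side tends to $0$.
\end{proof}

We can now determine all the admissible pairs.

\begin{thm}\label{thm-pairs}
The admissible pairs of the semigroup of Proposition \ref{prop-S} are exactly the pairs $(m,0)$, where $m$ is a constant function with integer value. Consequently, Theorem \ref{thm-main} holds.
\end{thm}

\begin{proof}
Integer constants are fixed by the semigroup, so these pairs are admissible. Conversely, let $(y,v)$ be admissible. Lemmas \ref{lem-continuous} and \ref{lem-discontinuous} give $w=0$. By Lemma \ref{lem-vt},
$$
\norm{v}=\lim_{\ul}\norm{P_{1/n}v_{1/n}}\leq\norm{w}=0.
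$$
Since $\norm{v_t}\leq\norm{v}$, we have $S_ty=y$ for any $t$. Then $y=P_tS_ty=P_ty$. Letting $t\to\infty$, we see that $y$ is constant. By (d) with $k=0$, this constant is an integer.

Now suppose that $A$ is an accretive operator for which all the orbits are mild solutions, as is the case for a generator. Then $\Dom A$ is dense in $\Lone(\Omega)$. By Theorem \ref{thm-Benilan}, any element of $A$ is admissible. So $\Dom A$ consists of integer constants, a contradiction.
\end{proof}

\begin{rk}
The second assertion of Theorem \ref{thm-main} shows that one cannot obtain a converse by weakening \eqref{range}, for instance to the tangential condition of Kobayashi \cite{Kob}. It also shows that the enlargement of the space in Theorem \ref{thm-dilation} cannot be avoided.
\end{rk}

\section{Applications to the nonlinear Hille--Yosida problem}\label{sec-appl}

We start with the classification stated in the introduction.

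\begin{proof}[Proof of Theorem \ref{thm-class}]
The case of $\ell^1(I)$ is contained in Theorem \ref{thm-l1}. Any other separable $\Lone$-space is isometric to $\Lone(\Omega)\oplus_1Y$, where $Y$ is a possibly trivial $\ell^1$-space. On this sum, consider the contraction semigroup $(S_t\oplus\Id_Y)_{t\geq0}$.

Let $((y,y'),(v,v'))$ be an admissible pair for it. We apply \eqref{adm} to the point $(z,y'+v')$. Since $[-v',v']=-\norm{v'}\leq0$, we find that $(y,v)$ is admissible for $(S_t)_{t\geq0}$. By Theorem \ref{thm-pairs}, $y$ is an integer constant. So an operator made of admissible pairs cannot have a dense domain, and there is no generator.
\end{proof}

In the theorems of Baillon and Reich, the bounded closed convex sets are weakly compact. The next result shows that weak compactness alone is not enough.

\begin{cor}\label{cor-compact}
Let $X$ be a Banach space containing a subspace linearly isometric to $\Lone(0,1)$, for example $\Lone(0,1)$, $\mathrm{C}([0,1])$ or $\ell^\infty$. Then some weakly compact convex subset of $X$ carries a contraction semigroup of isometries which has no generator in $X$.
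\end{cor}

\begin{proof}
We identify the subspace with $\Lone(\Omega)$ and take the order interval
$$
C=\{f\in\Lone(\Omega) : 0\leq f\leq1\}.
$$
It is convex and weakly compact. For $z\in\Lone(\Omega)$, let $\bar z=\min(\max(z,0),1)$. The constants $0$ and $1$ are fixed by $S_t$, so property (a) gives $S_t\bar z=\overline{S_tz}$. In particular, $C$ is invariant.

Suppose that the restriction of $(S_t)_{t\geq0}$ to $C$ has a generator $A\subset X\times X$. By \eqref{range}, there are $\lambda>0$ and $(y,v)\in A$ such that $y+\lambda v$ is the constant function $\frac12$. Then $y\in C$ and $v\in\Lone(\Omega)$. Moreover, $v<0$ on $\{y=1\}$ and $v>0$ on $\{y=0\}$.

Let $z\in\Lone(\Omega)$. By \eqref{bracket}, these signs imply that
$$
[y-S_\tau\bar z,v]=[y-S_\tau z,v],\qquad\tau\geq0.
$$
Since $0\leq y\leq1$ and $S_t$ is an isometry, we also have
$$
\norm{y-S_tz}=\norm{y-S_t\bar z}+\norm{\bar z-z},\qquad t\geq0.
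$$
Hence the inequality \eqref{adm} for $\bar z\in C$ implies the same inequality for $z$. So $(y,v)$ is admissible for the semigroup on the whole of $\Lone(\Omega)$. By Theorem \ref{thm-pairs}, $v=0$ and $y$ is an integer constant. This contradicts $y+\lambda v=\frac12$.
\end{proof}

\begin{rk}
Our example makes essential use of the $\Lone$-norm. We do not know whether a contraction semigroup without generator can exist on a closed convex subset of a reflexive Banach space. By \cite{Re1,Re2}, the norm of such a space could not be uniformly G\^ateaux differentiable.
\end{rk}

\end{document}
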